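\documentclass{amsart}

\usepackage{amssymb, amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\title[Neck pinches in generic families]{Neck pinches along generic
  families of mean curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We show that in a generic $p$-parameter family of mean curvature
  flows in $\R^3$ with spherical and cylindrical singularities, every
  member has only finitely many singular points. This applies in
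  particular to families of embedded spheres and of mean convex
  surfaces. More precisely, each neck pinch has an order $m\geq 2$,
  with $m=2$ in the nondegenerate case, and along each flow of the
  family the sum of the numbers $m-2$ is at most $p$. The main new
  ingredient is a backward uniqueness theorem through degenerate neck
  pinches.
\end{abstract}

\maketitle

\section{Introduction}
Consider the mean curvature flow $S_t\subset\R^3$ starting from a
smooth closed embedded surface $S_0$. We write $\cG$ for the set of
initial surfaces for which all tangent flows at singular points are
multiplicity one spheres or cylinders, and we call the cylindrical
singularities neck pinches. For $S_0\in\cG$ the flow continues
uniquely through its singularities, by Hershkovits-White~\cite{HW20}
and Choi-Haslhofer-Hershkovits~\cite{CHH22}. The set $\cG$ is open. It
contains all mean convex surfaces by White~\cite{White03, White15},
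and all embedded spheres by Brendle~\cite{Brendle16} and
Bamler-Kleiner~\cite{BK23}. It is also dense, by \cite{BK23} and
Chodosh-Choi-Mantoulidis-Schulze~\cite{CCMS24, CCMS24_2}.

Such a flow can have infinitely many singular points, as a thin torus
of revolution shows. Ilmanen~\cite[Problem 9]{Ilmanen} conjectured
that this does not happen generically. Sun-Xue~\cite{SX22, SX26} and
Sun-Wang-Xue~\cite{SWX25} showed that \emph{nondegenerate} neck
pinches are isolated and stable, and Sz\'ekelyhidi~\cite{Sz26} proved
that generically all neck pinches at the first singular time are
nondegenerate (see also \cite{Sz26_2}). The conjecture was then proved
for all times by Daniels-Holgate, Hershkovits and
Sz\'ekelyhidi~\cite{DHS26}, whose result also covers mean convex
hypersurfaces in higher dimensions.

The authors of \cite{DHS26} ask what can be said about generic
families of flows. Here degenerate neck pinches cannot be avoided. By
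the stability results above, the number of singular points is locally
constant among flows with no degenerate neck pinch, so any path in
$\cG$ from a round sphere to a dumbbell has to produce one. In this
paper we answer the question in $\R^3$, for any number of parameters.

To state the result, place a neck pinch at the origin of spacetime,
and use coordinates $x=(y,z)\in\R\times\R^2$ in which its axis is the
$y$-axis. Near the origin the flow is given by the level sets
$S_t=\{u=t\}$ of an arrival time function. The neck leaves the cross
section at $y$ at the time
\begin{equation*}
  T(y)=\max_{|z|\leq |y|}u(y,z).
\end{equation*}
We will see in Theorem~\ref{thm:order} that as $y\to0$, one of the
following holds:
\begin{itemize}
\item $T(y)=(c+o(1))\,y^2/|\log|y||$ with $c>0$. This is the
  nondegenerate case, and we say that the \emph{order} is $2$.
\item $T(y)=(c+o(1))\,y^m$ with $c\neq0$ and an integer $m\geq3$. We
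  say that the order is $m$.
\item $T(y)=O(|y|^m)$ for all $m$. We say that the order is infinite.
\end{itemize}
Rotationally symmetric degenerate neck pinches of finite order were
constructed by Angenent-Vel\'azquez~\cite{AV97}; see also
Chen~\cite{Chen26}. For $S_0\in\cG$ we set
\begin{equation*}
  \deg S_0=\sum_X\big(m(X)-2\big)\in\{0,1,\ldots,\infty\},
\end{equation*}
where $X$ runs over all neck pinches of the flow, at all times, and
$m(X)$ is the order. Our main result is the following.

\begin{thm}\label{thm:main}
  Let $\Lambda$ be a compact $p$-dimensional manifold, possibly with
  boundary. Let $F_\lambda:\Sigma\to\R^3$, for $\lambda\in\Lambda$, be
  a smooth family of embeddings of a closed surface, with unit normals
  $\nu_\lambda$ and $F_\lambda(\Sigma)\in\cG$. There are arbitrarily
  $C^\infty$-small functions $f$ on $\Sigma$ such that the surfaces
  $S^\lambda_0=(F_\lambda+f\nu_\lambda)(\Sigma)$ satisfy:
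  \begin{enumerate}
  \item For every $\lambda\in\Lambda$ the flow $S^\lambda_t$ has
    finitely many singular points, and $\deg S_0^\lambda\leq p$.
  \item For $1\leq j\leq p$ the set $\{\lambda : \deg
    S^\lambda_0\geq j\}$ has $\sigma$-finite $(p-j)$-dimensional
    Hausdorff measure.
  \end{enumerate}
\end{thm}

In fact these conclusions hold for almost every $f$ in a suitable
Hilbert cube. The case $p=0$ recovers the theorem of \cite{DHS26} for
surfaces, and with it the main theorem of \cite{Sz26}. For $p=1$ all
but countably many flows in the family have only spherical and
nondegenerate singularities, and each of the others has exactly one
degenerate neck pinch, of order $3$. The dimension bound for $j=1$ is
optimal, since the set $\{\deg\geq1\}$ separates spheres from
dumbbells. Letting $p$ be arbitrary, we see that the flows with
infinitely many singular points have infinite codimension in $\cG$.

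The proof depends on two results about individual flows.

\begin{thm}\label{thm:order}
  Every neck pinch is of one of the three types above. A neck pinch of
  finite order is an isolated singular point in spacetime.
\end{thm}

\begin{thm}\label{thm:backward}
  Let $S_0\in\cG$. Suppose that all neck pinches at time $t_0$ have
  finite order, and that the flow is smooth for $t\in(t_0,t_1]$. Let
  $\psi$ solve the conjugate linearized equation
  \begin{equation}\label{eq:adjoint}
    (\partial_t+\Delta+|A|^2-H^2)\psi=0
  \end{equation}
  for $t\in(t_0,t_1]$. If $\psi\to0$ locally smoothly away from the
  singular set as $t\searrow t_0$, then $\psi\equiv0$.
\end{thm}

In the nondegenerate case the isolatedness is due to \cite{SWX25}, and
Theorem~\ref{thm:backward} is \cite[Theorem 2]{DHS26}, where it is
proved in all dimensions. Isolatedness for certain surfaces of
revolution goes back to Altschuler-Angenent-Giga~\cite{AAG95}. Our
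proofs include the nondegenerate case, since neck pinches of different
orders can occur at the same time.

We do not prove that \emph{every} flow in $\cG$ has finitely many
singular times, as the conjecture of
Colding-Minicozzi~\cite{CM16} on the components of the singular set
would imply. Our results show only that a counterexample must contain
a neck pinch of infinite order, and that such flows have infinite
codimension. We also do not treat higher dimensions.

We now outline the proof. In Section~\ref{sec:order} we compare $u$
with approximate solutions that collapse onto a curve at a single
instant. All the homogeneous solutions of the linearized equation that
are not rotationally symmetric can be absorbed by changing the
approximate solution, and the first rotationally symmetric term
determines the order. This is related to the expansions used by
Sun-Wang-Xue~\cite{SWX25_2} to study the regularity of the singular
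set. Such expansions initially hold only before the singular time. We
carry them up to the axis by a maximum principle, using $1/H$ as a
barrier. (Equations for powers of $H$ also appear in
Colding-Minicozzi~\cite{CM26}.)

Having order at least $m$ imposes one condition for each homogeneous
solution of degree less than $m$. The location and axis of the neck
pinch, together with the approximate solution, supply free parameters
for all but $m-2$ of these. We then need the conditions to be
independent under perturbations of the initial surface. As in
\cite{HV92, Sz26, DHS26} this is dual to backward uniqueness for
\eqref{eq:adjoint}, but in a family we have to pass through degenerate
singularities. After a neck pinch of order $m\geq 3$ at time $0$ the
curvature can be of size $t^{-1+1/m}$, far above the Type I rate. In
Section~\ref{sec:backward} we construct a uniformly convex weight on
the retreating caps, whose gradient dominates this curvature. We use
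it in a logarithmic convexity argument in the style of
Agmon-Nirenberg~\cite{AN67} and
Escauriaza-Kenig-Ponce-Vega~\cite{EKPV08}. The form of the weight is
suggested by the half-space estimate of
Escauriaza-Seregin-\v{S}ver\'ak~\cite{ESS03}. Finally, in
Section~\ref{sec:proof} we deduce Theorem~\ref{thm:main} by a
dimension count, with genericity understood in the spirit of
Hunt-Sauer-Yorke~\cite{HSY92}.

\section{Preliminary results}\label{sec:prelim}
By a flow we mean the unit-regular, cyclic, integral Brakke flow
starting from a surface in $\cG$. We write $\cR$ for the regular part
of its spacetime track, and $\nu$ for the outward normal, so that the
velocity is $-H\nu$. Euclidean derivatives are denoted by $D$, and
derivatives on $S_t$ by $\nabla$. The linearized operator is
$J=\partial_t-\Delta-|A|^2$, and solutions of $Jw=0$ are called Jacobi
fields. We write $a\lesssim b$ for $a\leq Cb$, and $a\approx b$ if
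also $b\lesssim a$.

With $x=(y,z)$ we set $r=|x|$ and $z=\rho e^{i\theta}$. A \emph{cone}
is a set $\{\rho\geq\eta r\}$ with $\eta>0$. We will use the
polynomials
\begin{equation*}
  h_n=\sum_{2l\leq n}\frac{n!}{l!\,(n-2l)!}\,y^{n-2l}
  \Big(-\frac{\rho^2}{2}\Big)^l,\qquad \partial_yh_n=nh_{n-1}.
\end{equation*}

We rely on the following known results.

\smallskip
\noindent{\bf (A)} The set $\cG$ is open, and the flow from a surface
in $\cG$ is unique. If the initial surfaces converge smoothly to
$S_0\in\cG$, then the spacetime tracks converge, smoothly near $\cR$.
See \cite{HW20, CHH22} and \cite[Section 2]{Sz26}.

\smallskip
\noindent{\bf (B)} For each singular point $(x_0,t_0)$ there are a
ball $B$ around $x_0$ and an interval $I$ around $t_0$ such that
$S_t\cap B=\{u=t\}$ for $t\in I$, where $u:B\to I$ is $C^{1,1}$. The
singular points in $B\times I$ correspond to the critical points of
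$u$. Elsewhere $u$ is smooth, $|H|=1/|Du|$, the sign of $H$ is
constant, and
\begin{equation}\label{eq:derivs}
  |D^ku|\leq C_k|Du|^{2-k},\qquad k\geq2.
\end{equation}
The same $B$, $I$, $C_k$ and sign work for all sufficiently close
flows. If we rescale by $|H|$ at regular points converging to
$(x_0,t_0)$, then a subsequence converges smoothly, for nonpositive
times, to a shrinking sphere, a shrinking cylinder, a bowl soliton or
an ancient oval. This is the mean convex and canonical neighborhood
theorem of \cite{CHH22}, in the uniform form of
Bamler-Lai~\cite[Theorem 1.15]{BL25}; see also \cite{CM16_2}. When
working in $B$ we use the normal $-Du/|Du|$, so that $H>0$.

\smallskip
\noindent{\bf (C)} Translate a singular point to the origin. As
$\sigma\to0$ the functions $\sigma^{-2}u(\sigma x)$ converge in
$C^1_{loc}$. The limit is $-r^2/4$ at a spherical singularity, which
is therefore isolated. At a neck pinch it is $-\rho^2/2$ after a
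rotation, by Colding-Minicozzi~\cite{CM15}. In the latter case one of
the following holds on every cone, together with the corresponding
estimates for derivatives:
\begin{align}
  u+\rho^2/2&=\big(ch_2+o(r^2)\big)/|\log r|,\quad c>0
  &&\text{(nondegenerate)},\label{eq:nondeg}\\
  u+\rho^2/2&=O(r^3)&&\text{(degenerate)}.\label{eq:deg}
\end{align}
This is the normal form of \cite{SX22} and \cite[Theorem
1.4]{SWX25_2} (see also \cite[Section 2]{Sz26}), combined with
interior estimates and written in terms of $u$.

\smallskip
The arrival time solves $\cF[u]=0$, where
$\cF[u]=|Du|\operatorname{div}(Du/|Du|)+1$. With $\Pi$ the projection
onto $Du^\perp$, the linearization of $\cF$ is
\begin{equation*}
  L_uv=\tr(\Pi D^2v)-\frac{2D^2u(\Pi Dv,Du)}{|Du|^2}.
\end{equation*}
Along the flow we have $L_uv=-H^{-1}J(Hv)$. In particular $L_u$ is
parabolic along the level sets of $u$, and by \eqref{eq:derivs} it
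satisfies interior estimates at the scale $|Du|$. Taking $v=1/H$ gives
\begin{equation}\label{eq:gradsub}
  L_u|Du|=\frac{|A|^2}{H}\geq\frac{1}{2|Du|}.
\end{equation}

We first show that the flow depends on the initial surface in a
Lipschitz manner. The barriers are a global version of those in
\cite{HW20} and \cite[Section 4]{Sz26}.

\begin{prop}\label{prop:lipschitz}
  Let $S_0\in\cG$. There is a smooth function $W\geq c>0$ on $\cR$
  with $JW>0$, which equals $e^{Kt}|H|$ near the singular set for a
  constant $K$, such that the following hold.
  \begin{enumerate}
  \item Let $S_0',S_0''$ be sufficiently close to $S_0$, and at
    Hausdorff distance at most $\epsilon$ from each other. Then their
    arrival times satisfy $|u'-u''|\leq C\epsilon$ on a fixed ball
    around each singular point of $S_t$.
  \item Consider a sequence of such pairs converging to $S_0$, with
    $\epsilon\to0$, and write $S''_t$ as the normal graph of $\epsilon
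    w_\epsilon$ over $S'_t$, near compact subsets of $\cR$. If
    $w_\epsilon\to g$ uniformly at $t=0$, then a subsequence converges
    locally uniformly to a Jacobi field $w$ on $\cR$ with initial
    value $g$ and $|w|\leq CW$.
  \end{enumerate}
\end{prop}
\begin{proof}
  Using (B) and a partition of unity, choose a compactly supported
  vector field $\mathbf V$ on spacetime that points strictly outwards
  along $\cR$, has no $\partial_t$ component near $t=0$, and equals
  $\operatorname{sign}(H)\partial_t$ near the singular set. Let
  $\Psi_\sigma$ be the flow of $e^{Kt}\mathbf V$. To first order in
  $\sigma$ it moves the time slices with normal speed $W=e^{Kt}W_0$,
  where $W_0>0$ is independent of $K$ and equals $|H|$ near the
  singular set. Since $JH=0$, we have $JW=e^{Kt}(KW_0+JW_0)>0$ for
  large $K$.

  Let $\mathcal K',\mathcal K''$ be the closed spacetime regions
  enclosed by the two flows, and let $\mathcal B=\Psi_\sigma(\mathcal
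  K')$ for a small $\sigma>0$. At its regular points $\partial\mathcal
  B$ is a strict supersolution, that is, its outward velocity exceeds
  $-H$. Away from the singular set this follows from $JW>0$ and (A).
  Near the singular set $\Psi_\sigma$ is a reparametrization of time,
  which slows the flow down where $H>0$ and speeds it up where $H<0$.

  For $\sigma=C\epsilon$ we have $\mathcal
  K''\subset\operatorname{int}\mathcal B$ at time $0$. Suppose that
  this fails at some first time, at a point $X$, and consider the
  parabolic blowups at $X$, at time $-1$. The blowup of $\mathcal K''$
  is $\R^3$, a half-space, a solid cylinder of radius $\sqrt2$, a ball
  of radius $2$, or the complement of such a cylinder or ball. The
  blowup of $\mathcal B$ is empty, a half-space, a cylinder or ball of
  strictly smaller radius than these, or the complement of one of
  strictly larger radius. The cylinders and balls are centered at the
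  origin, and the half-spaces have the origin on their boundary. So
  the first blowup can lie in the second only if both are half-spaces.
  Then $X$ is a regular point of both boundaries, which contradicts
  the maximum principle.

  Therefore $\mathcal K''\subset\Psi_{C\epsilon}(\mathcal K')$, and
  the same holds with the flows exchanged. This gives (1), as well as
  $|w_\epsilon|\leq(C+o(1))W$ on compact subsets of $\cR$. The
  $w_\epsilon$ solve linear parabolic equations converging to $Jw=0$,
  so (2) follows.
\end{proof}

The next result controls a function near the axis of a neck pinch,
where the flow may have further singularities, in terms of its values
slightly away from the axis.

\begin{lemma}\label{lem:axis}
  Let the origin be a neck pinch. Let $0<\eta\leq\ell\leq1/2$, let
  $\sigma$ be small depending on $\eta$, and for $|y_0|\leq\sigma$ set
  $\mathcal T=\{|y-y_0|\leq\ell\sigma,\ \rho\leq\eta\sigma\}$. Suppose
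  that $q$ is smooth where $Du\neq0$, and that $|q|\leq M$ and
  $|Du||L_uq|\leq f$ on $\mathcal T$, for constants $M,f$. Assume
  either that $u$ has no critical point in $\mathcal T$, or that
  $q-Zu$ is $C^1$ for some smooth vector field $Z$. Then on $\mathcal
  T\cap\{y=y_0\}$ we have
  \begin{equation*}
    q\leq\max_{\mathcal T\cap\{\rho=\eta\sigma\}}q
    +C\eta\,(M/\ell+\sigma f),
  \end{equation*}
  where $C$ depends only on the constant $C_2$ in \eqref{eq:derivs}.
\end{lemma}
\begin{proof}
  We can assume $M>0$. By (C) we have $|Du|\leq2\eta\sigma$ on
  $\mathcal T$. The function $\Phi=2M(y-y_0)^2/(\ell\sigma)^2$
  therefore satisfies $|Du||L_u\Phi|\lesssim M/(\ell\sigma)$. Let
  $b=C(M/(\ell\sigma)+f)$ with $C$ large, and $\tilde q=q-\Phi+b|Du|$.
  By \eqref{eq:gradsub} we have $L_u\tilde q>0$, so $\tilde q$ has no
  interior maximum where $Du\neq0$.

  At a critical point $x_1$, (C) gives a unit vector $e$ and $c>0$
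  with $Du(x_1+he)=-che+o(h)$. Hence
  \begin{equation*}
    \tilde q(x_1+he)+\tilde q(x_1-he)-2\tilde q(x_1)=2bc|h|+o(h),
  \end{equation*}
  and $x_1$ is not an interior maximum either. On the two ends of
  $\mathcal T$ we have $q-\Phi\leq-M$. It follows that $\tilde
  q\leq\max_{\{\rho=\eta\sigma\}}q+2b\eta\sigma$ on $\mathcal T$.
\end{proof}

\begin{lemma}\label{lem:extend}
  Let the origin be a neck pinch, and let $\beta(r)$ be either $r^n$
  with $n\geq1$, or $r/|\log r|$. Suppose that $q$ is smooth where
  $Du\neq0$, that $q-Zu$ is $C^1$ for a smooth vector field $Z$, and
  that $|Du||L_uq|\lesssim\beta(r)/r$.
  \begin{enumerate}
  \item If $q=O(\beta(r))$ on every cone, then $q=O(\beta(r))$ on a
    ball.
  \item If in addition $q(\sigma x)/\beta(\sigma)$ converges to a
    polynomial as $\sigma\to0$, locally uniformly on $\{\rho>0\}$,
    then the convergence is uniform on bounded sets.
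  \end{enumerate}
\end{lemma}
\begin{proof}
  Let $M(\sigma)=\sup_{B_\sigma}|q|$. Lemma~\ref{lem:axis}, applied to
  $\pm q$ with $\ell=1/2$, gives $M(\sigma)\leq
  C_\eta\beta(\sigma)+C\eta M(2\sigma)$ for small $\sigma$. Choosing
  $\eta$ so that $C\eta\beta(2\sigma)\leq\beta(\sigma)/2$ and
  iterating, we get (1). For (2) we use Lemma~\ref{lem:axis} with
  $\ell=\sqrt\eta$. The error term is then $O(\sqrt\eta\,
  \beta(\sigma))$, and we let first $\sigma$ and then $\eta$ tend to
  zero.
\end{proof}

Finally we solve the linearized equation through isolated
singularities. Given a time $T$, we call a smooth function $w$ on
$\cR\cap\{0\leq t<T\}$ \emph{admissible} if $w/W$ is bounded and $Jw$
has compact support in this set.

\begin{prop}\label{prop:linear}
  Suppose that all singular points before time $T$ are isolated. For
  $g\in C^\infty(S_0)$ and $F\in C_c^\infty(\cR\cap\{0\leq t<T\})$
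  there is a unique admissible $w$ with initial value $g$ and $Jw=F$.
  It satisfies
  \begin{equation}\label{eq:maxprinciple}
    \sup_{S_t}\frac{|w|}{W}\leq b(t):=\sup_{S_0}\frac{|g|}{W}
    +\int_0^t\sup_{S_{t'}}\frac{|F|}{W}\,dt'.
  \end{equation}
\end{prop}
\begin{proof}
  There are finitely many singular points before any time $T'<T$. We
  first show that an admissible solution satisfies
  \eqref{eq:maxprinciple}, which implies uniqueness. Since
  $J(bW)\geq|F|$, the bound is preserved between singular times.
  Suppose that it holds before a singular time $t_0$. Nothing remains
  of the flow near a spherical singularity after time $t_0$, so
  consider a neck pinch at time $t_0$, located at $x=0$.

  Near it $v=w/|H|$ is bounded and solves $L_uv=0$, and $|v|\leq
  e^{Kt_0}b(t_0)$ on $\{u<t_0\}$. By (C), a point $x\neq0$ with
  $u(x)\geq t_0$ has $\rho=o(r)$. We apply Lemma~\ref{lem:axis} with
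  $y_0=y(x)$, $\sigma=|y_0|$ and $\ell=1/2$. The tube contains no
  critical point, and its lateral boundary lies in $\{u<t_0\}$. Hence
  $\limsup_{x\to0}|v|\leq e^{Kt_0}b(t_0)+C\eta\sup|v|$ for every
  $\eta$. It follows that $\limsup_{t\searrow t_0}\sup_{S_t}|w|/W\leq
  b(t_0)$, and the bound continues past $t_0$.

  For existence, suppose that $w$ has been found before time $t_0$. By
  interior estimates it extends smoothly to the regular part of
  $S_{t_0}$. Choose smooth functions on $S_{t_0+\epsilon}$, bounded by
  $b(t_0)W$, which converge to $w(\cdot,t_0)$ locally smoothly on the
  regular part as $\epsilon\to0$. The solutions with these initial
  values are bounded by $bW$, and a subsequence converges to the
  required continuation.
\end{proof}

\section{The order of a degenerate neck pinch}\label{sec:order}
In this section the origin is a neck pinch, with tangent flow given by
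$u_0=-\rho^2/2$. The linearized operator at $u_0$ is
\begin{equation*}
  L_0=\rho^{-1}\partial_\rho+\rho^{-2}\partial_\theta^2+\partial_y^2.
\end{equation*}
The functions $\rho^{j^2}e^{\pm ij\theta}h_n$, for $j,n\geq0$, are
solutions of $L_0v=0$, homogeneous of degree $j^2+n$. Let $\cY_d$ be
the space of real linear combinations of those of degree $d$, and
$\cY'_d$ the subspace with $j\geq1$, so that $\cY_d=\cY_d'\oplus\R
h_d$. For $m\geq3$ we set
\begin{equation}\label{eq:Dm}
  \cP_m=\bigoplus_{3\leq d<m}\cY_d',\qquad
  D_m=\sum_{0\leq d<m}\dim\cY_d=m+4+\dim\cP_m.
\end{equation}

We work on $\Omega=\{\rho>r^{9/8},\ r<r_0\}$, where $r_0$ may be
decreased a finite number of times. We write $w=O_*(d)$ if for all
$k\geq0$ and $\delta>0$ there are $C,N$ such that
\begin{equation*}
  |D^kw|\leq C\rho^{d-k-\delta}(r/\rho)^N\quad\text{on }\Omega.
\end{equation*}
Suppose that $U-u_0=O_*(3)$ and $DU=-z+o(\rho)$ on $\Omega$.
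Differentiating the coefficients of $L_U$ shows that
\begin{equation}\label{eq:LU}
  L_U=L_0+O_*(1)\cdot D^2+O_*(0)\cdot D.
\end{equation}

\begin{lemma}\label{lem:model}
  Let $d\geq0$ be an integer. If $w=O_*(d)$ and $L_0w=O_*(d-1)$, then
  $w=Y+O_*(d+1)$ for some $Y\in\cY_d$. The size of $Y$, and the
  constants for the remainder, are bounded linearly in terms of the
  constants in the hypotheses.
\end{lemma}
\begin{proof}
  Multiplying by a cutoff function of $\rho/r^{17/16}$ changes $w$ by
  a term that is $O_*(n)$ for every $n$. We can therefore assume that
  $w$ is defined for all $y$ and all small $\rho>0$, with compact
  support in $y$ for each $\rho$. In the variables
  $\rho=\sqrt2e^{-\tau/2}$, $y=e^{-\tau/2}\xi$ we have
  \begin{equation*}
    \partial_\tau w=\Big(\partial_\xi^2-\frac{\xi}{2}\partial_\xi
    +\frac12\partial_\theta^2\Big)w+E,\qquad
    |E|\lesssim e^{-(d+1-\delta)\tau/2}(1+|\xi|)^N.
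  \end{equation*}
  The operator on the right is self-adjoint for the measure
  $e^{-\xi^2/4}d\xi\,d\theta$. Its eigenvalues are $-n/2$ for
  $n\geq0$, with eigenspaces given by $\cY_n$. We integrate the
  components with $n\leq d$ from $\tau=\infty$, and use Duhamel's
  formula for the others. The homogeneous terms with $n<d$ vanish
  since $w=O_*(d)$. We obtain $Y\in\cY_d$ with
  $\|w-Y\|_{L^2}\lesssim e^{-(d+1-\delta)\tau/2}$, and interior
  estimates give the same bound pointwise for $\xi$ in any bounded
  set.

  For large $N'$, a large multiple of
  $e^{-(d+1-\delta)\tau/2}(1+\xi^2)^{N'}$ is a supersolution of the
  inhomogeneous equation where $|\xi|$ is large. By the maximum
  principle it bounds $|w-Y|$ everywhere. The derivative bounds follow
  by interpolation with $w-Y=O_*(d)$ on balls of radius $\rho/2$, at
  the cost of increasing $\delta$ slightly.
\end{proof}

We next construct the approximate solutions. Let $P=(P_d)\in\cP_m$,
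and write the $j=1$ component of $P_d$ as $(b_d\cdot z)h_{d-1}$, with
$b_d\in\R^2$. Consider the curve $z=\sum_db_dy^{d-1}$, and the Fermi
coordinates $(s,\zeta)$ defined by its arclength and its parallel
normal frame, agreeing with $(y,z)$ to first order at the origin. Let
$\zeta=\varrho e^{i\vartheta}$ and $Z=\partial_s$. The Euclidean
metric is
\begin{equation}\label{eq:fermi}
  (1-\mathbf k(s)\cdot\zeta)^2ds^2+|d\zeta|^2,
\end{equation}
where $\mathbf k$ is the curvature of the curve. Let $\cA_n$ denote
the formal series in the monomials
$s^a\varrho^b(\log\varrho)^le^{ij\vartheta}$ with $b\geq n$, having
finitely many terms of each degree $a+b$. We also fix an integer
$M\geq m+5$.

\begin{lemma}\label{lem:tubes}
  There are functions $U_P=-\varrho^2/2+V_P$, where $V_P$ is a finite
  sum in $\cA_3$ with coefficients depending smoothly on $P$, such
  that $U_0=u_0$ and the following hold.
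  \begin{enumerate}
  \item $\cF[U_P]$ and $Z\cF[U_P]$ are $O(r^{M-3})$ on
    $\{\varrho>0\}$.
  \item $U_P-u_0=O_*(3)$ and $\cF[U_P]=O_*(M-1)$, and the same bounds
    hold for their derivatives with respect to $P$.
  \item If $P,P'$ differ only in degree $d$, then
    $U_P-U_{P'}=P_d-P'_d+O_*(d+1)$. On a full ball this difference is
    $O(r^{d-1/2})$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Let $U=-\varrho^2/2+V$, with $V=\sum_{d\geq3}V_d\in\cA_3$ decomposed
  by degree. In the metric \eqref{eq:fermi} we have
  $|DU|\in\varrho(1+\cA_1)$ and
  $\operatorname{div}(DU/|DU|)\in-\varrho^{-1}+\cA_0$, so
  $\cF[U]\in\cA_1$. The part of $\cF[U]$ of degree $d-2$ is
  $L_0V_d+R_d$. Here $L_0$ is written in the variables
  $(s,\varrho,\vartheta)$, and $R_d$ depends only on $V_3,\ldots,
  V_{d-1}$ and the Taylor coefficients of $\mathbf k$ of order at most
  $d-3$.

  Applying $L_0$ to $s^a\varrho^b(\log\varrho)^le^{ij\vartheta}$ gives
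  \begin{equation*}
    \Big((b-j^2)\log\varrho+l\Big)s^a\varrho^{b-2}
    (\log\varrho)^{l-1}e^{ij\vartheta}
    +a(a-1)s^{a-2}\varrho^b(\log\varrho)^le^{ij\vartheta}.
  \end{equation*}
  By induction on $a$ and $l$, the map $L_0:\cA_3\to\cA_1$ is
  surjective in each degree, and it is injective on the terms with
  $|j|=1$. Fix a linear right inverse $L_0^{-1}$ preserving $j$. Let
  $V_d$ be the sum of $-L_0^{-1}R_d$ and the $j\geq2$ components of
  $P_d$, written in Fermi coordinates, and let $V_P=\sum_{d\leq
  M}V_d$.

  The residual $\cF[U_P]$ is an analytic function of finitely many
  elements of $\cA_1$, and its terms of degree at most $M-2$ vanish.
  This gives (1). It also gives (2), since the two coordinate systems
  differ by $O(r^2)$, which is much smaller than $\rho$ on $\Omega$.

  In (3) the lower degree terms of $V$ agree, and the claim is clear
  for the components with $j\geq2$. Changing $b_d$ by $b$ changes
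  $\zeta$ by $-by^{d-1}+O(r^d)$, and $s$ by $O(r^{d-1})$. It changes
  $\mathbf k$ first at order $d-3$, which alters only the $|j|=1$ part
  of $R_d$. So the leading term of $U_P-U_{P'}$ is $(b\cdot z)y^{d-1}$
  plus an element of $\cA_3$ of degree $d$ with $|j|=1$. By (2) and
  \eqref{eq:LU} this leading term is annihilated by $L_0$. By the
  injectivity above it equals $(b\cdot z)h_{d-1}$. The same
  description gives the bound on a full ball.
\end{proof}

Increasing $M$ changes $U_P$ by $O(r^M)$, so the following condition
does not depend on $M$:
\begin{equation}
  |u-U_P|\leq Cr^m\ \text{ on }B_{r_0},\quad
  \text{for some }P\in\cP_m. \tag{$\mathrm H_m$}
\end{equation}
Under $(\mathrm H_m)$, interpolation with the $C^{1,1}$ bounds gives
$Du=-z+O(r^{5/4})$. Hence $|Du|\approx\rho$ on $\Omega$, and
interpolation with \eqref{eq:derivs} gives $u-U_P=O_*(m)$. The
constants depend only on $C$, $r_0$, $|P|$ and those in
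\eqref{eq:derivs}.

We will apply Lemma~\ref{lem:extend} to $Z(u-U_P)$. The Lie derivative
of the metric \eqref{eq:fermi} along $Z$ is $O(\varrho)$.
Differentiating the operator $\cF$ along the flow of $Z$, we therefore
get
\begin{equation}\label{eq:commute}
  L_f(Zf)=Z\cF[f]+\mathbf a\cdot D^2f+\mathbf b\cdot Df
\end{equation}
wherever $Df\neq0$. Here $\mathbf a,\mathbf b$ are smooth functions of
$x$ and $Df/|Df|$, and $\mathbf a$ vanishes where $\varrho=0$.

\begin{lemma}\label{lem:forcing}
  If $|u-U_P|\lesssim r^\gamma$ near the origin, with $2<\gamma\leq
  M-3$, then $q=Z(u-U_P)$ satisfies $|Du||L_uq|\lesssim r^{\gamma-1}$.
\end{lemma}
\begin{proof}
  Write $U=U_P$ and $w=u-U$. The $C^{1,1}$ bounds give $|Dw|\lesssim
  r^{\gamma/2}$. Since $ZU\in\cA_3$, we have
  $|D^kZU|\lesssim\varrho^{3-k-\delta}$ for $k\leq2$ and any
  $\delta>0$. Let $K$ be large.

  Where $\varrho^2\leq Kr^\gamma$ we have $|Du|\lesssim r^{\gamma/2}$.
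  By \eqref{eq:commute}, $|L_u(Zu)|\lesssim\varrho+|Du|$, and also
  $|L_u(ZU)|\lesssim\varrho^{1-\delta}+\varrho^{2-\delta}/|Du|$. The
  claim follows for small $\delta$.

  Where $\varrho^2\geq Kr^\gamma$ we have $|Du|\approx\varrho$, and so
  $|D^kw|\lesssim\varrho^{2-k}$ for all $k$. Interpolating on balls of
  radius $\varrho/10$ gives
  \begin{equation*}
    E:=|D^2w|+|Dw|/\varrho\lesssim r^{\gamma-1/2}\varrho^{-2}.
  \end{equation*}
  Now $L_uq=L_u(Zu)-L_U(ZU)+(L_U-L_u)ZU$. By \eqref{eq:commute} and
  Lemma~\ref{lem:tubes} the difference of the first two terms is
  $O(\varrho E+r^{M-3})$. The last term is $O(\varrho^{1-\delta}E)$.
  As $\varrho\geq r^{\gamma/2}$, the claim again follows for small
  $\delta$.
\end{proof}

\begin{prop}\label{prop:expansion}
  At a degenerate neck pinch $(\mathrm H_3)$ holds. If $(\mathrm H_m)$
  holds, then there are $P\in\cP_{m+1}$ and $c\in\R$ such that on a
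  full neighborhood of the origin
  \begin{equation}\label{eq:expansion}
    u-U_P=ch_m+o(r^m),\qquad Z(u-U_P)=cmh_{m-1}+o(r^{m-1}).
  \end{equation}
  If $c=0$, then $(\mathrm H_{m+1})$ holds.
\end{prop}
\begin{proof}
  We have $L_u\partial_yu=0$, and by \eqref{eq:deg},
  $\partial_yu=O(r^2)$ on cones. Lemma~\ref{lem:extend} extends this
  bound to a ball. Integrating from the plane $y=0$, which lies in a
  cone, we get $(\mathrm H_3)$ with $P=0$.

  Assume $(\mathrm H_m)$, and let $w=u-U_P=O_*(m)$. Applying
  \eqref{eq:LU} along the segment from $U_P$ to $u$ gives
  $L_0w=O_*(m-1)$. By Lemma~\ref{lem:model} we have
  $w=ch_m+P_m+O_*(m+1)$ for some $P_m\in\cY_m'$. We add $P_m$ to $P$.
  By Lemma~\ref{lem:tubes}(3) we then have
  \begin{equation*}
    w=ch_m+O_*(m+1)\ \text{ on }\Omega,\qquad
    w=O(r^{m-1/2})\ \text{ on a ball}.
  \end{equation*}
  Lemmas~\ref{lem:forcing} and \ref{lem:extend}, with
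  $\beta=r^{m-1}$, give the second formula in \eqref{eq:expansion}.
  The first follows by integrating along $Z$ from the plane $s=0$,
  which is the plane $y=0$.

  If $c=0$, then $w=O_*(m+1)$, and another application of
  Lemma~\ref{lem:model} shows that $w=O(r^{m+1})$ and $Zw=O(r^m)$ on
  cones. We now use Lemma~\ref{lem:forcing} with $\gamma=m$, and
  Lemma~\ref{lem:extend} with $\beta=r^m$. This gives $Zw=O(r^m)$ on a
  ball, and integrating gives $(\mathrm H_{m+1})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
  In the nondegenerate case we set $m=2$, $U=u_0$, $(s,\zeta)=(y,z)$
  and $\beta(r)=r/|\log r|$. Lemma~\ref{lem:extend}, applied to
  $\partial_yu$, shows that \eqref{eq:nondeg} and its $y$-derivative
  hold on a full neighborhood of the origin. In the degenerate case we
  iterate Proposition~\ref{prop:expansion}. If $(\mathrm H_m)$ holds
  for all $m$, then $T(y)=O(|y|^m)$ for all $m$. Otherwise
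  \eqref{eq:expansion} holds with $c\neq0$ for some $m\geq3$, and we
  set $U=U_P$ and $\beta(r)=r^{m-1}$.

  When $m$ is finite we have $U=-(1/2+o(1))\varrho^2$ and
  $|u-U|\lesssim r\beta(r)$. So the maximum defining $T(y)$ is
  attained where $\varrho=o(r)$, and $T$ has the stated asymptotics.
  We also have $|D(u-U)|^2\lesssim r\beta(r)$ by interpolation. It
  follows that near the origin the critical points of $u$, and the set
  $\{u\geq0\}$, lie in
  \begin{equation*}
    \cN_K=\{\varrho^2\leq K|s|\beta(|s|)\}
  \end{equation*}
  for some $K$. For any $K$ we have $\varrho=o(|s|)$ and
  $ZU=O(\varrho^{3-\delta})=o(\beta(|s|))$ on $\cN_K$. Hence
  \begin{equation}\label{eq:slope}
    Zu=(c_\pm+o(1))\,\beta(|s|)\quad\text{on }\cN_K\cap\{\pm s>0\},
  \end{equation}
  with $c_\pm\neq0$. The origin is therefore an isolated critical
  point.
\end{proof}

Note that for $m\geq3$ the order is at least $m$ if and only if
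$(\mathrm H_m)$ holds. We conclude this section by linearizing this
condition.

\begin{prop}\label{prop:pairs}
  Let $m\geq3$.
  \begin{enumerate}
  \item Suppose that $u$ satisfies $(\mathrm H_3)$. In the space of
    bounded solutions of $L_uv=0$ on $B_{r_0}\cap\{u<0\}$, with the
    supremum norm, those with $v=O_*(m)$ form a closed subspace of
    codimension at most $D_m$. On this subspace the constants in
    $O_*(m)$ are bounded by multiples of $\sup|v|$.
  \item Suppose that $u,u'$ satisfy $(\mathrm H_m)$ with parameters
    $P,P'$, and that $|u-u'|+|P-P'|\leq\epsilon$ on $B_{r_0}$. Then
    \begin{equation*}
      (u-u')-(U_P-U_{P'})=\epsilon\,O_*(m).
    \end{equation*}
  \end{enumerate}
  The estimates are uniform given $r_0$, the constants in $(\mathrm
  H_3)$ or $(\mathrm H_m)$ and in \eqref{eq:derivs}, and bounds for
  $P,P'$.
\end{prop}
\begin{proof}
  In (1), interior estimates give $v=O_*(0)$. If $v=O_*(d)$, then
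  $L_0v=O_*(d-1)$ by \eqref{eq:LU}. So $v=Y+O_*(d+1)$, where $v\mapsto
  Y\in\cY_d$ is a bounded linear map. The claim follows by induction
  on $d$.

  In (2), let $R=u-U_P$, $R'=u'-U_{P'}$ and $w=R-R'$. Near a point of
  $\Omega$ both flows are graphs over a cylinder, with uniform bounds
  at the scale $\rho$. Interior estimates for the difference of the
  two graphs give $w=\epsilon O_*(0)$. Let
  $U^\sigma=U_{P'+\sigma(P-P')}$. Since $\cF[u]=\cF[u']=0$, we have
  \begin{equation*}
    \cF[U_P+R]-\cF[U_P+R']=\cF[U_{P'}+R']-\cF[U_P+R']
    =-\int_0^1L_{U^\sigma+R'}(\partial_\sigma U^\sigma)\,d\sigma.
  \end{equation*}
  Here $\partial_\sigma U^\sigma=\epsilon O_*(3)$ and
  $L_{U^\sigma}\partial_\sigma U^\sigma=\epsilon O_*(M-1)$. Since
  $R'=O_*(m)$, we also have
  \begin{equation*}
    L_{U^\sigma+R'}-L_{U^\sigma}=O_*(m-2)\cdot D^2+O_*(m-3)\cdot D.
  \end{equation*}
  So the right hand side above is $\epsilon O_*(m-1)$. By
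  \eqref{eq:LU} the left hand side is $L_0w+O_*(1)\cdot
  D^2w+O_*(0)\cdot Dw$. Thus if $w=\epsilon O_*(d)$ with $d<m$, then
  Lemma~\ref{lem:model} gives $w=Y+\epsilon O_*(d+1)$ with
  $Y\in\cY_d$. We know that $w=O_*(m)$, without the factor $\epsilon$,
  so $Y=0$. We conclude by induction on $d$.
\end{proof}

\section{Backward uniqueness}\label{sec:backward}
In this section we prove Theorem~\ref{thm:backward}. We take $t_0=0$,
and first study the flow for $t>0$ near a neck pinch of finite order
$m$, using the notation from the proof of Theorem~\ref{thm:order}. We
describe the side $s>0$; the other side is treated by replacing $s$
with $-s$. We write $\beta=\beta(s)$, and $o(1)$ refers to $s\to0$.
Note that $\beta=o(s)$, and that on $\cN_K$ we have
\begin{equation}\label{eq:gradbounds}
  \beta\lesssim|Du|\lesssim(s\beta)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:caps}
  For any $K$, on $\cN_K$ near the origin we have
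  $|D(Zu)|=o(\beta)/|Du|$ and $D^2_\zeta u\leq-c$ for some $c>0$.
\end{lemma}
\begin{proof}
  Let $x\in\cN_K$. By \eqref{eq:slope} and \eqref{eq:gradbounds} we
  have $Zu=(c_++o(1))\beta(s(x))$ on the ball of radius $R|Du(x)|$
  around $x$, for any fixed $R$. By \eqref{eq:commute} we have
  $L_u(Zu)=O((s\beta)^{1/2})$, with the corresponding derivative
  bounds at the scale $|Du|$. Since $|Du|^2(s\beta)^{1/2}=o(\beta)$,
  interior estimates for $Zu-c_+\beta(s(x))$ give the first claim.

  Suppose that the second claim fails along a sequence $x_i\to0$, and
  rescale by $|Du(x_i)|^{-1}$ at $x_i$. By (B) a subsequence converges
  to a sphere, cylinder, bowl or oval. On the limit $\partial_yu$ is
  constant, that is, $\nu\cdot\partial_y$ is a constant multiple of
  $H$. This excludes the compact limits, and forces the axis of the
  cylinder or bowl to be parallel to $\partial_y$. In both cases
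  $D^2_zu$ is negative definite, which is a contradiction.
\end{proof}

Fix a large $K$, and let $\hat u(s)$ be the maximum of $u(s,\cdot)$ on
the disk $\varrho^2\leq Ks\beta$. It is attained at a unique point,
which is interior. So $\hat u$ is smooth for $s>0$, with $\hat
u'=(c_++o(1))\beta$ and $|\hat u''|\lesssim1$. If $c_+<0$, then $\hat
u<0$, and nothing remains on this side for $t>0$. We therefore assume
that $c_+>0$, so $\hat u\approx s\beta$.

For small $s_1$ and $t>0$ we call $S_t\cap\cN_K\cap\{0<s<s_1\}$ a
\emph{cap}. On a cap, Lemma~\ref{lem:caps} gives $|D_\zeta
u|^2\approx\hat u-t$, and therefore
\begin{equation}\label{eq:H}
  H^{-2}\approx\hat u(s)-t+\beta^2,\qquad
  \beta H\lesssim1,\qquad s^{-1}\lesssim\beta H^2\lesssim H,\qquad
  t\lesssim s\beta.
\end{equation}
Let $\mu=|\nabla s|$. By \eqref{eq:slope} we have
\begin{equation}\label{eq:mu}
  -\nu\cdot Ds\approx\beta H,\qquad \mu^2+\beta^2H^2\approx1.
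\end{equation}
Lemma~\ref{lem:caps} and \eqref{eq:H} also give
$|D^2u(Z,\cdot)|=o(\beta H)$. Let $X$ be a unit tangent vector, and
$X^\perp$ its component orthogonal to $Z$. Since $A=-HD^2u$ on tangent
vectors, we get
\begin{equation}\label{eq:A}
  cH|X^\perp|^2-o(\beta H^2)\leq A(X,X)\leq CH|X^\perp|^2+o(\beta H^2).
\end{equation}
From $\Hess s=D^2s-(\nu\cdot Ds)A$ it follows that
\begin{equation}\label{eq:hess-s}
  \Hess s(X,X)\geq c\beta H^2|X^\perp|^2-o(\beta^2H^3)-C,\qquad
  \Delta s\geq c\beta H^2.
\end{equation}

In the rest of this section a dot denotes the derivative with respect
to $-t$ along the normal trajectories.

\begin{lemma}\label{lem:weight}
  If $s_1$ is small enough, then for small $t>0$ there is a smooth
  function $G$ on the cap, equal to $s^{3/2}$ for $s\geq s_1/2$, such
  that
  \begin{gather*}
    G\approx s^{3/2},\qquad|\nabla G|\approx s^{1/2}\mu,\qquad
    \Hess G\geq cs^{1/2}\beta^2H^3,\\
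    |\dot G|\lesssim s^{1/2}H,\qquad
    |\nabla\dot G|\lesssim s^{1/2}\beta H^3,\qquad
    |\ddot G|+|\Delta^2G|\lesssim s^{1/2}H^3.
  \end{gather*}
\end{lemma}
\begin{proof}
  Let $\chi_0$ be a cutoff function equal to $1$ on $(-\infty,2]$ and
  to $0$ on $[3,\infty)$. For a small $\delta>0$ define
  \begin{equation*}
    \omega=\frac{\beta^2\chi_0(\hat u/t)}{(\hat u-t+\beta^2)^{3/2}},
    \qquad g(s,t)=s+\delta\int_s^{s_1}(s'-s)\,\omega(s',t)\,ds',
    \qquad G=g^{3/2}.
  \end{equation*}
  We evaluate these at a point of the cap, so $\hat u(s)\geq t$. On
  the support of the integrand $t\leq\hat u(s')\leq3t$, and so
  $\beta(s')\approx\beta(s)$. We substitute $\sigma=\hat
  u(s')-t+\beta(s')^2$. Then $H^{-2}\lesssim\sigma\lesssim t$,
  $d\sigma\approx\beta\,ds'$, $s'-s\lesssim\sigma/\beta$ and
  $|\partial_t^k\omega|\lesssim\beta^2\sigma^{-3/2-k}$. This gives
  \begin{gather*}
    |g-s|\lesssim t^{1/2}=o(s),\qquad|g_s-1|\lesssim\delta\beta H,\\
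    |g_t|\lesssim H,\qquad|g_{st}|\lesssim\beta H^3,\qquad
    |g_{tt}|\lesssim H^3.
  \end{gather*}
  We fix $\delta$ so that $g_s\geq1/2$. We have
  $g_{ss}=\delta\omega\lesssim\beta^2H^3$, and using $|\hat
  u''|\lesssim1$ also $|\partial_s^kg|\lesssim H^{k-1}$ for $1\leq
  k\leq4$.

  By \eqref{eq:derivs} we have $|\nabla^ks|\lesssim H^{k-1}$ and
  $|\ddot s|\lesssim H^3$. Moreover $\dot s=-H^2Zu/|Z|^2$, so
  Lemma~\ref{lem:caps} gives $|\dot s|\lesssim\beta H^2$ and
  $|\nabla\dot s|\lesssim\beta H^3$. All the claims except for the
  Hessian bound now follow from the chain rule and \eqref{eq:H}.

  For the Hessian, \eqref{eq:hess-s} gives
  \begin{equation*}
    s^{-1/2}\Hess G(X,X)\geq c\beta H^2|X^\perp|^2
    +c\,(\omega+s^{-1})\,ds(X)^2-o(\beta^2H^3)-C.
  \end{equation*}
  By \eqref{eq:H} we have $\beta H^2\gtrsim\beta^2H^3+s^{-1}$. We also
  have $\omega+s^{-1}\gtrsim\beta^2H^3+s^{-1}$. Indeed, if $\hat
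  u\leq2t$ then $\omega\approx\beta^2H^3$, and otherwise
  $H^{-2}\approx s\beta$, so that $\beta^2H^3\lesssim s^{-1}$. Since
  $|X^\perp|^2+ds(X)^2\approx1$, the two error terms are absorbed once
  $s_1$ is small.
\end{proof}

We will use the following inequality for smooth flows.

\begin{lemma}\label{lem:convexity}
  Let $\psi$ solve \eqref{eq:adjoint} on a smooth compact flow, and
  not vanish identically at any time. For a smooth function $\phi$ set
  $\chi=e^\phi\psi$, $I=\log\int_{S_t}\chi^2$, and
  \begin{gather*}
    V=|\nabla\phi|^2+\dot\phi+|A|^2-\tfrac12H^2,\qquad
    B=HA+2\Hess\phi,\\
    Q=\dot V+2\nabla\phi\cdot\nabla V-\tfrac12\Delta\tr B.
  \end{gather*}
  Then
  \begin{equation*}
    \frac{\dot I}{2}\int\chi^2=\int V\chi^2-|\nabla\chi|^2,\qquad
    \frac{\ddot I}{2}\int\chi^2\geq\int2B(\nabla\chi,\nabla\chi)+Q\chi^2.
  \end{equation*}
\end{lemma}
\begin{proof}
  Along the vector field $-\partial_t+2\nabla\phi$ the metric has
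  derivative $2B$. Let $\mathcal D\chi=\dot\chi+
  2\nabla\phi\cdot\nabla\chi+\frac12(\tr B)\chi$. Equation
  \eqref{eq:adjoint} becomes $\mathcal D\chi=\Delta\chi+V\chi$. The
  derivative of $\int\chi^2$ is $2E$, where
  \begin{equation*}
    E=\int\chi\,\mathcal D\chi=\int V\chi^2-|\nabla\chi|^2.
  \end{equation*}
  Differentiating the last expression along the same vector field, and
  integrating by parts, gives
  \begin{equation*}
    \dot E=\int2(\mathcal D\chi)^2+2B(\nabla\chi,\nabla\chi)+Q\chi^2.
  \end{equation*}
  The inequality follows since $E^2\leq\int\chi^2\int(\mathcal
  D\chi)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:backward}]
  Suppose that $\psi\not\equiv0$. By backward uniqueness on smooth
  time intervals, $\psi(\cdot,t)\not\equiv0$ for all small $t>0$. By
  Theorem~\ref{thm:order} there are finitely many singular points at
  time $0$, and hence finitely many caps. We call the complement in
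  $S_t$ of the sets $\{s<s_1/2\}$ in the caps the \emph{outer region}.
  It stays in a compact subset of $\cR$ as $t\to0$. We extend $G$ to
  the outer region as the restriction of a fixed smooth positive
  function on $\R^3$.

  Choose $\kappa\in(3/4,1)$ with $\kappa>1-1/(2m)$ for all orders $m$
  that occur. We apply Lemma~\ref{lem:convexity} with
  \begin{equation*}
    \phi=\alpha G,\qquad\alpha=t^{-\kappa}.
  \end{equation*}
  On the caps we write $a=\alpha s^{1/2}$ and $\Gamma=a\beta$. Since
  $s\beta\gtrsim t$, we have $\Gamma\gtrsim
  t^{1-1/(2m)-\kappa}/|\log t|$. So $\Gamma\to\infty$ uniformly as
  $t\to0$, and in particular $H/a\lesssim1/\Gamma\to0$. Below, $t$ is
  always sufficiently small.

  \medskip
  \noindent{\bf Claim.} There are constants $C_1,C\geq0$ such that
  \begin{equation}\label{eq:ODI}
    \ddot I\geq C_1\alpha\dot I+2\kappa(\kappa+1)
    (1-Ct^{1-\kappa})\,t^{-2}\langle\phi\rangle,
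  \end{equation}
  where $\langle\cdot\rangle$ is the average with respect to $\chi^2$.

  \medskip
  We first work on a cap. By Lemma~\ref{lem:weight} and \eqref{eq:A},
  \begin{equation}\label{eq:B}
    B\geq ca\beta^2H^3-C\beta H^3\geq\tfrac c2a\beta^2H^3.
  \end{equation}
  Expanding $Q$ and using \eqref{eq:derivs}, we find
  \begin{equation*}
    Q=\ddot\phi+4\nabla\phi\cdot\nabla\dot\phi
    +(4\Hess\phi-2HA)(\nabla\phi,\nabla\phi)-\Delta^2\phi+O(aH^3).
  \end{equation*}
  Here
  \begin{equation*}
    \ddot\phi=\kappa(\kappa+1)\frac{\phi}{t^2}
    +\frac{2\kappa\alpha}{t}\dot G+\alpha\ddot G,\qquad
    \nabla\phi\cdot\nabla\dot\phi=\frac\kappa t|\nabla\phi|^2
    +\alpha^2\nabla G\cdot\nabla\dot G.
  \end{equation*}
  The unit vector $X$ in the direction of $\nabla s$ has
  $|X^\perp|\lesssim\beta H$, so \eqref{eq:A} gives
  $HA(\nabla\phi,\nabla\phi)\lesssim a^2\mu^2\beta H^3$. From
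  Lemma~\ref{lem:weight} we now obtain
  \begin{equation*}
    Q\geq\kappa(\kappa+1)\frac{\phi}{t^2}+c\frac{a^2\mu^2}{t}
    +c\,\Gamma^2\mu^2aH^3-C\Big(\frac{aH}{t}+\Gamma\mu\,aH^3+aH^3\Big).
  \end{equation*}
  Where $\mu$ is smaller than a suitable constant, \eqref{eq:mu} gives
  $\beta H\approx1$. By \eqref{eq:H} we then have $t\approx\hat
  u\gtrsim\beta^2\approx H^{-2}$. At the other points we use
  $H/a\lesssim1/\Gamma$. In both cases
  \begin{equation}\label{eq:aHt}
    \frac{aH}{t}\lesssim\frac{a^2\mu^2}{\Gamma t}+aH^3.
  \end{equation}
  So with a smaller $c$ and a larger $C$,
  \begin{equation}\label{eq:Q}
    Q\geq\kappa(\kappa+1)\frac{\phi}{t^2}+c\frac{a^2\mu^2}{t}
    +c\,\Gamma^2\mu^2aH^3-CaH^3.
  \end{equation}

  The last term is not absorbed pointwise near the tip, where $\mu$
  vanishes. To deal with it, let $\eta(s)$ be a cutoff function equal
  to $1$ for $s\leq s_1/2$ and vanishing near $s_1$, and consider the
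  vector field $Y=\eta\,a^2\beta^2H^3\nabla s$. By \eqref{eq:hess-s},
  \begin{equation*}
    \operatorname{div}Y\geq\eta\big(c\,\Gamma\beta^2H^2
    -C\Gamma\mu\big)aH^3-C\alpha^2\mathbf 1_{\{s\geq s_1/2\}}.
  \end{equation*}
  Let $\mathcal E=\int\eta\big(a\beta^2H^3|\nabla\chi|^2
  +\Gamma^2\mu^2aH^3\chi^2\big)$. Then
  \begin{equation*}
    \int\chi^2\operatorname{div}Y=-2\int\chi\,Y\cdot\nabla\chi
    \lesssim\mathcal E.
  \end{equation*}
  Using $\Gamma\mu\leq1+\Gamma^2\mu^2$ and \eqref{eq:mu}, we get
  \begin{equation*}
    \int\eta\,\Gamma aH^3\chi^2\lesssim\mathcal E
    +\int\eta\,aH^3\chi^2+\alpha^2\int_{\{s\geq s_1/2\}}\chi^2.
  \end{equation*}
  As $\Gamma\to\infty$, this shows that any fixed multiple of
  $\int\eta\,aH^3\chi^2$ is absorbed by the positive terms in
  \eqref{eq:B} and \eqref{eq:Q}, up to an error
  $O(\alpha^2)\int\chi^2$ on the outer region.

  On the outer region the geometry is bounded and $G\geq c$. There
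  $2B\geq-C_1\alpha$, and $Q\geq\kappa(\kappa+1)\phi/t^2-
  C(\alpha^3+\alpha/t)$, where $\alpha^3+\alpha/t\lesssim
  t^{1-\kappa}\phi/t^2$. The only remaining error is bounded below by
  \begin{equation*}
    -C_1\alpha\int|\nabla\chi|^2=\frac{C_1}{2}\alpha\dot I\int\chi^2
    -C_1\int\alpha V\chi^2.
  \end{equation*}
  On the outer region $\alpha V\lesssim t^{1-\kappa}\phi/t^2$, while
  on the caps
  \begin{equation*}
    \alpha V\lesssim t^{1-\kappa}\Big(\frac{a^2\mu^2}{t}
    +\frac{\phi}{t^2}+\frac{aH}{t}\Big).
  \end{equation*}
  The first and last of these terms are absorbed as above, using
  \eqref{eq:aHt}. This proves the Claim.

  \medskip
  On the caps $s\gtrsim t^{1/2}$, so $\langle\phi\rangle\gtrsim
  t^{3/4-\kappa}$. Since $\alpha$ is integrable, integrating
  \eqref{eq:ODI} twice shows that for small $t$
  \begin{equation}\label{eq:firstgrowth}
    \dot I>0,\qquad I\geq ct^{3/4-\kappa}.
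  \end{equation}
  We compare this with the unweighted norm of $\psi$. Since $JW>0$,
  the integral $\int|\psi|W$ is nondecreasing in $t$, so $\int|\psi|$
  is bounded as $t\to0$. By \eqref{eq:H} we have $|A|\lesssim1/t$, and
  interior estimates give $\int\psi^2\lesssim t^{-2}$. By Jensen's
  inequality,
  \begin{equation*}
    2\langle\phi\rangle\geq-\log\langle e^{-2\phi}\rangle
    =I-\log\int\psi^2\geq I-C|\log t|.
  \end{equation*}
  Fix $\epsilon>0$ with $2\epsilon<\min\{1-\kappa,\kappa-3/4\}$. From
  \eqref{eq:ODI} and \eqref{eq:firstgrowth} we get
  \begin{equation*}
    \ddot I\geq\kappa(\kappa+1)(1-Ct^{2\epsilon})\,t^{-2}I.
  \end{equation*}
  The function $I_0=t^{-\kappa}+t^{\epsilon-\kappa}$ satisfies the
  opposite inequality for small $t$. At some small time choose
  $\delta>0$ with $I>\delta I_0$ and $\dot I>\delta\dot I_0$. These
  inequalities persist as $t$ decreases, and so
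  \begin{equation}\label{eq:growth}
    \int e^{2\alpha G}\psi^2\geq e^{\delta\alpha}.
  \end{equation}

  The set $\{G\leq\delta/4\}$ contributes at most
  $Ct^{-2}e^{\delta\alpha/2}$ to this integral. The set
  $\{G\geq\delta/4\}$ stays in a compact subset of $\cR$. There we use
  the following local estimate of Escauriaza and
  Fern\'andez~\cite{EF03, Fer03} (see also \cite{Nguyen10}): if a
  solution of a backward uniformly parabolic equation with smooth
  coefficients on $B_1\times[0,1]$ vanishes at $t=0$, then it is
  bounded by $Ce^{-1/(Ct)}$ on $B_{1/2}$ for small $t$. Since
  $\kappa<1$, the contribution of $\{G\geq\delta/4\}$ tends to zero.
  This contradicts \eqref{eq:growth}.
\end{proof}

\section{Proof of the main result}\label{sec:proof}
We first show that the linearized conditions at different neck pinches
can be controlled independently from the initial surface.

Let $S_0\in\cG$, and let $X_1,\ldots,X_n$ be distinct neck pinches of
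its flow, where $X_i$ has order at least $m_i\geq3$. Let $T$ be the
latest of their times, and assume that
\begin{equation}\label{eq:noflat}
  \text{there is no neck pinch of infinite order at a time }t<T.
\end{equation}
By Theorem~\ref{thm:order}, Proposition~\ref{prop:linear} then
applies. Let $\cW$ be the space of admissible functions, and $\cW_0$
the subspace of those with $w/H=O_*(m_i)$ at each $X_i$. We set
$D=\sum_iD_{m_i}$.

\begin{prop}\label{prop:independent}
  The functions $g\in C^\infty(S_0)$ whose admissible Jacobi field
  lies in $\cW_0$ form a subspace of codimension exactly $D$, which is
  closed for the supremum norm.
\end{prop}
\begin{proof}
  Closedness follows from \eqref{eq:maxprinciple} and
  Proposition~\ref{prop:pairs}(1), which also gives
  $\dim\cW/\cW_0\leq D$. It remains to prove two claims.

  \medskip
  \noindent{\bf Claim 1.} We have $\dim\cW/\cW_0=D$.

  For $f\in C_c^\infty(\{-2<u_0<-1\})$, let $v_f$ be the bounded
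  solution of $L_0v_f=-f$ that vanishes for $u_0\leq-2$. The
  coefficients of degree less than $m$ in the eigenfunction expansion
  of $v_f$ on $\{u_0>-1\}$ are $D_m$ linearly independent functionals
  of $f$. So there is a $D_m$-dimensional space $\mathcal H_m$ of such
  functions in which $v_f=O_*(m)$ only for $f=0$.

  For $f_i\in\mathcal H_{m_i}$ and small $\sigma$, let $w_i$ be the
  admissible function with zero initial value and
  $Jw_i=\sigma^{-2}|H|f_i(x/\sigma)$ near $X_i$, in coordinates
  centered at $X_i$, and $Jw_i=0$ elsewhere. By
  \eqref{eq:maxprinciple} we have $|w_i|\lesssim W\sup|f_i|$,
  uniformly in $\sigma$. It is enough to show that for small $\sigma$
  the sum $\sum w_i$ lies in $\cW_0$ only if all $f_i$ vanish.

  Suppose that this fails along a sequence $\sigma\to0$. Among the
  $X_i$ with $f_i\neq0$, keep only those with the earliest time. The
  discarded $w_i$ vanish up to that time. After normalizing and
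  passing to a subsequence, we can assume that $X_1$ is among the
  points kept, that the remaining $f_i$ are bounded, and that $f_1\to
  f\neq0$. Let $v=\sum w_i/|H|$ near $X_1$. The functions $v(\sigma
  x)$ are uniformly bounded and vanish where $\sigma^{-2}u(\sigma
  x)<-3$, so they converge to $v_f$ away from the axis. On the unit
  ball they solve the homogeneous equation for $\sigma^{-2}u(\sigma
  x)$, and these arrival times satisfy $(\mathrm H_3)$ uniformly. By
  Proposition~\ref{prop:pairs}(1) the $v(\sigma x)$ are $O_*(m_1)$
  with uniform constants. Hence $v_f=O_*(m_1)$, which is a
  contradiction.

  \medskip
  \noindent{\bf Claim 2.} The admissible Jacobi fields map onto
  $\cW/\cW_0$.

  Let $\ell$ be a linear functional on $\cW$ that vanishes on $\cW_0$
  and on all Jacobi fields. We must show that $\ell=0$. Extend the
  coefficients of $J$ smoothly to slightly negative times. For a test
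  function $F$ on the extended regular set, supported in $\{t<T\}$,
  let $w_F\in\cW$ have zero initial value and $Jw_F=F$ for $t\geq0$.
  Define $\psi(F)=\ell(w_F)$.

  Among the $w\in\cW$ with $Jw$ supported in a fixed compact set,
  those in $\cW_0$ form a subspace of finite codimension that is
  closed for the norm $\sup|w|/W$. So $\ell$ is bounded on such $w$,
  and by \eqref{eq:maxprinciple}, $\psi$ is a distribution. It
  vanishes for $t<0$. If $\eta$ is a test function, then
  $\eta-w_{J\eta}$ is a Jacobi field. Moreover $\eta\in\cW_0$, since
  $\eta$ vanishes near the $X_i$. Therefore
  $\psi(J\eta)=\ell(\eta)=0$.

  Thus $\psi$ solves \eqref{eq:adjoint} on the regular set, and so it
  is smooth there, including at the singular times. By backward
  uniqueness on smooth time intervals, $\psi$ vanishes up to the first
  singular time. By \eqref{eq:noflat} and Theorem~\ref{thm:backward}
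  it then vanishes up to the next one, and by induction it vanishes
  for all $t<T$. Any $w\in\cW$ is the sum of a Jacobi field and
  $w_{Jw}$, so $\ell=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Choose $\eta_1,\eta_2,\ldots\in C^\infty(\Sigma)$ whose span is
  dense in $C^0(\Sigma)$, scaled so that $\sum_l\|\eta_l\|_{C^k}$ is
  finite for every $k$. We give the cube $[-1,1]^{\mathbb N}$ its
  product topology and product probability measure. For $a$ in the
  cube we let $f_a=\sum a_l\eta_l$ and
  $S^{a,\lambda}_0=(F_\lambda+f_a\nu_\lambda)(\Sigma)$. After scaling
  the $\eta_l$, all $f_a$ lie in a prescribed $C^\infty$ neighborhood
  of zero, and by (A) all $S_0^{a,\lambda}$ lie in $\cG$. We will show
  that $f=f_a$ has the required properties for almost every $a$.

  Fix $m_1,\ldots,m_n\geq3$, and let $j=\sum(m_i-2)$ and $D=\sum
  D_{m_i}$. A \emph{marking} $\xi$ consists, for each $i$, of a
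  spacetime point $X_i$, an axis $e_i\in S^2$, and $P_i\in\cP_{m_i}$.
  We work in one of countably many charts for $(\lambda,\xi)$, on
  which the $e_i$ are completed smoothly to orthonormal frames. By
  \eqref{eq:Dm} the space of markings has dimension
  \begin{equation*}
    \sum_i(4+2+\dim\cP_{m_i})=D-j.
  \end{equation*}
  Let $\cZ_N$ be the set of $(a,\lambda,\xi)$ with the following
  properties. The $X_i$ are distinct neck pinches of $S^{a,\lambda}_t$
  with axes $e_i$, and they satisfy \eqref{eq:noflat}. At $X_i$ the
  condition $(\mathrm H_{m_i})$ holds with the parameter $P_i$, with
  $C=N$ and with $r_0=1/N$.

  \medskip
  \noindent{\bf Claim.} For each point of $\cZ_N$ there are a
  neighborhood, a set $E\subset\mathbb N$ with $D$ elements, and a
  constant $L$, such that any two points of $\cZ_N$ in the
  neighborhood satisfy
  \begin{equation}\label{eq:graph}
    |a_E-a'_E|\leq L\Big(\Big\|\sum_{l\notin E}(a_l-a_l')\eta_l
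    \Big\|_{C^0}+|\lambda-\lambda'|+|\xi-\xi'|\Big).
  \end{equation}
  Here $a_E=(a_l)_{l\in E}$.

  \medskip
  We apply Proposition~\ref{prop:independent} to the flow at the given
  point. Varying $f$ by $\eta_l$ moves its initial surface with normal
  speed $(\nu_\lambda\cdot\nu)\eta_l$, and these functions have dense
  span. We can therefore choose $E$ so that no nontrivial linear
  combination of them with $l\in E$ has its Jacobi field in $\cW_0$.

  Suppose that \eqref{eq:graph} fails for this $E$, for every
  neighborhood and every $L$. We get a sequence of pairs converging to
  the given point, along which $\epsilon=|a_E-a_E'|$ is positive and
  the bracket in \eqref{eq:graph} is $o(\epsilon)$. By
  Proposition~\ref{prop:lipschitz}, along a subsequence the
  differences of the two flows, divided by $\epsilon$, converge to an
  admissible Jacobi field $w$. Its initial value is a nontrivial
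  combination of the $(\nu_\lambda\cdot\nu)\eta_l$ with $l\in E$.

  Let $u,u'$ be the arrival times of the two flows, each written in
  the coordinates given by its own $i$-th marked point and axis. The
  markings differ by $o(\epsilon)$, and the arrival times are
  uniformly Lipschitz. So $|u-u'|\leq C\epsilon$ on a fixed ball, and
  $\epsilon^{-1}(u'-u)\to w/H$ locally uniformly on $\Omega$. Also
  $\epsilon^{-1}(U_{P_i}-U_{P_i'})\to0$.
  Proposition~\ref{prop:pairs}(2) now gives $w/H=O_*(m_i)$. This holds
  for each $i$, so $w\in\cW_0$, contradicting the choice of $E$. This
  proves the Claim.

  \medskip
  By separability $\bigcup_N\cZ_N$ is covered by countably many sets
  on which \eqref{eq:graph} holds. Extending Lipschitz functions, each
  of these sets lies in a graph
  \begin{equation}\label{eq:Phi}
    a_E=\Phi(a_{\mathbb N\setminus E},\lambda,\xi).
  \end{equation}
  Here $(\lambda,\xi)$ ranges over a compact cube in $\R^{p+D-j}$, and
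  $\Phi$ is a continuous map to $\R^D$ that is uniformly Lipschitz in
  $(\lambda,\xi)$. Fix $a_{\mathbb N\setminus E}$. If $j>p$, then the
  image of $\Phi$ has measure zero in $\R^D$. If $j\leq p$, then by
  the coarea formula almost every fiber of $\Phi$ has finite $\mathcal
  H^{p-j}$-measure. The graph \eqref{eq:Phi} is compact, so the
  $\mathcal H^{p-j}$-measure of its slice at $a$ is a Borel function
  of $a$, and the set of $a$ with nonempty slice is compact. We can
  therefore use Fubini's theorem. For almost every $a$, and all
  choices of $m_1,\ldots,m_n$, we conclude that the set
  \begin{equation}\label{eq:badset}
    \Big\{\lambda\,:\,(a,\lambda,\xi)\in\bigcup_N\cZ_N
    \text{ for some }\xi\Big\}
  \end{equation}
  is empty if $j>p$, and has $\sigma$-finite $\mathcal
  H^{p-j}$-measure if $j\leq p$.

  Fix such an $a$, and suppose that some flow $S_t^{a,\lambda}$ has a
  neck pinch of infinite order. All other singular points are isolated
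  by Theorem~\ref{thm:order}, so the neck pinches of infinite order
  form a compact set, and there is an earliest one. It satisfies
  \eqref{eq:noflat} and $(\mathrm H_{p+3})$. Then $\lambda$ lies in
  the set \eqref{eq:badset} for $n=1$ and $j=p+1$, which is a
  contradiction.

  So for every $\lambda$ all singular points are isolated, and by
  compactness there are finitely many. In particular
  \eqref{eq:noflat} always holds. If $\deg S_0^{a,\lambda}=j>0$, we
  mark all the degenerate neck pinches and take the $m_i$ to be their
  orders. Then $\lambda$ lies in one of the sets \eqref{eq:badset} for
  this $j$. This proves (1) and (2).
\end{proof}

\end{document}
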